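# Exact simulation of the Brownian signature in polynomial expected time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample, with no bias, all iterated integrals of length at most $m$ of $d$-dimensional Brownian motion and time. For each $m$ the expected cost is polynomial in $d$. The case $m=2$ is the Lévy area problem. The algorithm returns a random piecewise linear path whose iterated integrals have exactly the Brownian law. Consequently, every SDE with bounded smooth coefficients has approximations of any strong order at constant expected cost per step. The construction extends the path-matching idea of the shifted ODE method of Foster, Lyons and Oberhauser to non-Gaussian integrals.

## 1. Introduction

For a path $X:[0,1]\to\mathbb R^d$ put $X^0_t=t$. Its step-$m$ signature $S(X)$ is the family
$$S^w(X)=\int_{0<t_1<\dots<t_k<1}dX^{w_1}_{t_1}\cdots dX^{w_k}_{t_k},\qquad w\in\{0,\dots,d\}^k,\quad 0\le k\le m .$$
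For Brownian motion $W$ we use Stratonovich integrals; the Itô integrals are linear functions of these. High-order strong schemes for SDEs take $S(W)$ as their random input [15]. Generating this input is the classical obstacle to implementing them.

### Previous results

* **Lévy area, $d=2$.** Gaines and Lyons [11] gave a sampler, which relies on numerical integration.
* **Lévy area, general $d$.** Root-mean-square error $\varepsilon$ costs $O(\varepsilon^{-2})$ by Fourier series [16], and $O(\varepsilon^{-1})$ by the methods of Wiktorsson [20] and Mrongowius and Rößler [18]. Flint and Lyons [8] list generation for $d>2$ as an open problem. Jelinčič et al. [14] report that no exact method, and no fast almost-exact method, is known for $d>2$. The recent study of the area matrix by Dela Cruz and Oberhauser [5] also concerns length two.
* **Longer integrals.** Zhang [21] gave an approximate coupling for length three. He describes its generation as the central unresolved problem of higher-order pathwise approximation.
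* **Schemes that avoid these integrals.** In Wasserstein distance, Davie [4] obtained arbitrary order for nondegenerate diffusion matrices. Without nondegeneracy, the schemes in [4, 8] have order at most one.
* **Exact simulation of diffusions.** The general algorithm of Blanchet and Zhang [2] has infinite expected running time; see [1] for recent progress. The signature solves a highly degenerate SDE, and I know of no result in this line that samples it in finite expected time.

I have seen the preprints [1, 5] only in excerpt.

### New results

We use the usual model of random variate generation [6]. Real arithmetic, comparisons, $\sqrt{\ }$, $\exp$, $\log$, and uniform and normal draws each have unit cost.

**Theorem 1.** There is an absolute constant $c_0$ with the following property. For every $m\ge2$ there is an algorithm which, given $d$, returns a piecewise linear path $\widehat W:[0,1]\to\mathbb R^d$ and its signature, such that:

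1. $S(\widehat W)$ has exactly the law of $S(W)$;
2. the expected number of operations is at most $C_m(d+1)^{c_0m^2}$;
3. the length of $\widehat W$ has finite moments of all orders.

The law conditional on a prescribed value of $W_1$ can be sampled at the same cost.

**Theorem 2.** Let $V_0,\dots,V_d$ be bounded smooth vector fields with all derivatives bounded, and let $dX=V_0(X)\,dt+\sum_iV_i(X)\circ dW^i$. Fix an integer $r\ge1$ and take $m=2r+2$. Concatenate $M$ independent, Brownian-rescaled paths from Theorem 1. Let $\widehat X$ solve the ODE driven by this path, with $\widehat X_0=X_0$. Then there is a coupling with
$$\Big\|\max_{k\le M}|X_{k/M}-\widehat X_{k/M}|\Big\|_2=O(M^{-r}).$$
The same bound holds for the explicit step-$m$ Taylor scheme, whose expected cost is $O(M)$.

Thus accuracy $\varepsilon$ costs $O(\varepsilon^{-1/r})$ for every $r$, with no ellipticity, Hörmander or commutativity assumption. The order-$\frac12$ barriers [3, 7] do not apply, because they concern methods that use linear measurements of $W$. These are complexity results: the constants are very large, and I do not claim that the algorithm is practical.

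### The idea

Foster, Lyons and Oberhauser [9] replace Brownian motion by a piecewise linear path, shifted so that its increment and first two time integrals are exactly the Brownian ones. Those integrals are linear in the path, so their shift is Gaussian.

We shift the vertices of an $N$-piece polygon so that *all* integrals match. The shift depends on the unknown signatures of $N$ small Brownian bridges. However, we only need the *law* of the shifted polygon, and known moments determine its density up to about $N^{-2}$. A rejection sampler therefore needs the $N$ small signatures only with probability about $N^{-2}$. It calls itself less than once on average, so the recursion terminates.

Absorbing small areas into perturbed Gaussian increments is also the idea behind Davie's couplings [4]. The self-similarity of the area law is used in [14]. We use the squeeze and series methods of [6], and Huber's argument for the correctness of recursive samplers [12].

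## 2. Notation and standard facts

Constants $C,c>0$ depend only on $m$. An exponent $O(m)$ is at most an absolute constant times $m$. Norms of linear maps are Hilbert–Schmidt unless marked "op".

Let $\mathbb T$ be the tensor algebra on $e_0,\dots,e_d$, truncated above degree $m$, with the words as an orthonormal basis. Its dimension is $D\le2(d+1)^m$, and $|xy|\le\sqrt{m+1}\,|x||y|$.

We use the following properties of signatures [10]. Concatenating paths multiplies signatures (Chen's identity). The logarithm of a signature is a Lie polynomial. Inversion reverses words up to sign, so $|y^{-1}|=|y|\ge1$ for a signature $y$.

Let $\mathfrak n\subset\mathbb T$ be the space of Lie polynomials with no linear term. Let $n=\dim\mathfrak n$, and let $\Pi$ be the orthogonal projection onto $\mathfrak n$. A *loop* is a path on $[0,1]$ from $0$ to $0$. If $y,y'$ are loop signatures, then $\log(yy'^{-1})\in\mathfrak n$.

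Let $B_t=W_t-tW_1$ be the Brownian bridge, and set
$$Y=S(B),\qquad \nu=\operatorname{Law}(Y),\qquad \kappa=\mathbb E|Y|^4\ge1,\qquad \nu^*(dy)=\kappa^{-1}|y|^4\,\nu(dy).$$
The substitution $e_0\mapsto e_0+W_1$ turns $Y$ into $S(W)$, and $W_1$ is independent of $Y$. So it suffices to sample $\nu$. The recursion will sample $\nu^*$.

Write $\gamma$ for standard Gaussian measure.

**(F1)** If $F$ is Hilbert-valued and lies in the Wiener chaoses of order at most $k$, then $\|F\|_p\le p^{k/2}\|F\|_2$ for $p\ge2$. Its Malliavin derivative satisfies $\|\nabla F\|_2\le\sqrt k\,\|F\|_2$ [13]. This applies to $Y$ with $k=m$, and $\|Y\|_2\le C\sqrt D$.

**(F2)** A vector-valued polynomial $f$ of degree at most $k$ on $\mathbb R^l$ satisfies
$$|f(g)|\le C_k\big(l(1+|g|)\big)^k\|f\|_{L^2(\gamma)},\qquad g\in\mathbb C^l.$$
This follows from its Hermite expansion.

**(F3)** Each entry of $\mathbb E\,Y^{\otimes4}$ is computable in $C$ operations. Indeed, the coordinates of $Y$ are polynomials in those of $S(W)$. The shuffle identity turns their products into sums of longer integrals. Finally, $\mathbb E\,S(W)=\exp(e_0+\frac12\sum_{i\ge1}e_i^2)$ at every truncation level [17].

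## 3. Three estimates

The first estimate is standard.

**Lemma 1.** Let $B^N$ interpolate $B$ linearly at the times $j/N$. Then $\|S(B)-S(B^N)\|_2\le C\sqrt{D/N}$.

*Proof.* Each word involves at most $m$ components, so we may assume $d\le m$.

First consider $W$. Let $s_j$ and $\bar s_j$ be the signatures of its $j$th segment and of the corresponding chord. Scaling gives $\|s_j-\bar s_j\|_2\le C/N$. Since areas have mean zero, $|\mathbb E(s_j-\bar s_j)|\le CN^{-3/2}$. Also $|\mathbb Es_j-1|+\|s_j-1\|_2^2\le C/N$, and likewise for $\bar s_j$.

The difference $\Delta_j=s_1\cdots s_j-\bar s_1\cdots\bar s_j$ equals $\Delta_{j-1}s_j+\bar s_1\cdots\bar s_{j-1}(s_j-\bar s_j)$. By independence,
$$\|\Delta_j\|_2^2\le(1+C/N)\|\Delta_{j-1}\|_2^2+CN^{-3/2}\|\Delta_{j-1}\|_2+CN^{-2}.$$
Hence $\|\Delta_N\|_2^2\le C/N$. For the bridge, substitute $e_0\mapsto e_0-W_1$ and use Hölder's inequality and (F1). ∎

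**Lemma 2.** There is $K\le(CD)^{m+1}$ such that, for all $\ell\in\mathbb T$:

(a) $|\ell|^2\le K^2\int_0^1\mathbb E\langle\ell,S(W|_{[0,t]})\rangle^2\,dt$;

(b) $|\langle\ell,y\rangle|\le K|y|\,\|\langle\ell,Y\rangle\|_2$ for all $y\in\operatorname{supp}\nu$.

*Proof.* In case (a), let $f_\ell=\langle\ell,S(W|_{[0,t]})\rangle\in L^2(dt\otimes\mathbb P)$. In case (b), let $f_\ell=\langle\ell,Y\rangle$.

For $\alpha\in\mathbb N^d$, let $\mathbb T_\alpha$ be spanned by the words containing each letter $i\ge1$ exactly $\alpha_i$ times. Let $\pi_\alpha$ project onto the chaos of order $\alpha_i$ in the $i$th component, for every $i$. If $\ell\in\mathbb T_\beta$, then $\pi_\alpha f_\ell=0$ unless $\alpha\le\beta$.

Suppose $\ell\in\mathbb T_\alpha$ and $\pi_\alpha f_\ell=0$. Translate the Gaussian path by $s\phi$, where $\phi$ is a polygon (a loop in case (b)). By the Cameron–Martin formula, the mean of the translated $f_\ell$ has no $s^{|\alpha|}$ term. By multilinearity, the coefficient of that term is $\ell$ applied to the signature of $\phi$. So $\ell$ annihilates all these signatures.

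In case (b), Lemma 1 now gives $f_\ell=0$. In case (a), the polynomial $\langle\ell,e^{x_1}\cdots e^{x_m}\rangle$ vanishes on an open subset of $(\mathbb R^{d+1})^m$. Every coordinate of $\ell$ is one of its coefficients, so $\ell=0$.

Now write a general $\ell$ as $\sum_\alpha\ell_\alpha$. In case (b), we may take $\ell_\alpha$ orthogonal to $\{\ell'\in\mathbb T_\alpha:f_{\ell'}=0\}$ without changing $\ell$ on $\operatorname{supp}\nu$. Up to relabelling letters there are at most $C$ possible $\alpha$, and $\dim\mathbb T_\alpha\le C$. Equivalence of norms therefore gives
$$|\ell_\alpha|\le C\|\pi_\alpha f_{\ell_\alpha}\|_2\le C\|f_\ell\|_2+C\sum_{|\beta|>|\alpha|}|\ell_\beta|.$$
Downward induction on $|\alpha|$ yields $|\ell|\le(CD)^{m+1}\|f_\ell\|_2$, which proves both claims. ∎

The next lemma says that shifting the path can move its signature in every direction. Let $H$ be the Cameron–Martin space of loops, with norm $\|\dot\phi\|_{L^2}$. Write $S_t$ for the signature on $[0,t]$, and $\operatorname{Ad}_yx=yxy^{-1}$. Define $\mathcal J:H\to\mathfrak n$ by
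$$\mathcal J\phi=(\partial_\phi Y)\,Y^{-1}=\sum_{i=1}^d\int_0^1\operatorname{Ad}_{S_t}e_i\;\dot\phi^i_t\,dt .$$

**Lemma 3.** For $k\ge1$, with probability at least $1-e^{-k}$,
$$|\mathcal J^*\ell|\ge c\,(Dk)^{-O(m)}|\ell|\qquad\text{for all }\ell\in\mathfrak n .$$

*Proof.* **Reduction to Brownian motion.** The space $\mathfrak n'=\mathfrak n\oplus\operatorname{span}(e_1,\dots,e_d)$ is invariant under $\operatorname{Ad}_{S_t}$. On it define
$$Q(\ell)=\sum_{i=1}^d\int_0^{1/2}\langle\ell,\operatorname{Ad}_{S_t}e_i\rangle^2\,dt.$$
The functions $\dot\phi$ are exactly those of mean zero, and $\langle e_j,\operatorname{Ad}_{S_t}e_i\rangle=\delta_{ij}$. Hence
$$|\mathcal J^*\ell|^2\ge\inf_{x\in\mathbb R^d}Q\Big(\ell+\sum_ix_ie_i\Big).$$
It suffices to bound $Q$ below on the unit sphere of $\mathfrak n'$. On $[0,\frac12]$ the bridge law has density at most $2^{d/2}$ relative to Wiener measure. We work with Brownian motion and pay this factor at the end.

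**An algebraic bound.** For a word $v$ of length $l$, let $[v]=[e_{v_1},[e_{v_2},\dots,e_{v_l}]]$. Then $\operatorname{Ad}_{S_t}e_i=\sum_wS_t^w\,[wi]$. The Dynkin–Specht–Wever theorem [19] states that a Lie polynomial $\ell$ equals $\sum_v\ell^v[v]/|v|$. By Cauchy–Schwarz, $|\ell|^2\le\sum_v\langle\ell,[v]\rangle^2$. Since $[w00]=0$ and $[wi0]=-[w0i]$,
$$|\ell|^2\le2\sum_{w}\sum_{i\ge1}\langle\ell,[wi]\rangle^2,\qquad\ell\in\mathfrak n'.\tag{1}$$

**One direction.** Fix a unit vector $\ell\in\mathfrak n'$. Split $[0,\frac12]$ into $M\ge4$ intervals of length $s=1/(2M)$, with left endpoints $t_j$. Let $Q_j$ be the contribution of interval $j$ to $Q(\ell)$, and put $\ell_j=(\operatorname{Ad}_{S_{t_j}}|_{\mathfrak n'})^*\ell$. Chen's identity, scaling, Lemma 2(a) and (1) give
$$\mathbb E[Q_j\mid\mathcal F_{t_j}]\ge\tfrac12s^{2m}K^{-2}|\ell_j|^2 .$$
By (F1) and the Paley–Zygmund inequality, $Q_j$ exceeds half its conditional mean with conditional probability at least $c$. So this happens for some $j$, except with probability $e^{-cM}$.

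**All directions.** Put $R_0=C\sqrt D\,M^{m/2}$. By (F1) with $p=M$, outside an event of probability $(M+1)e^{-M}$,
$$\max_j|S_{t_j}|\le R_0\qquad\text{and}\qquad\int_0^{1/2}|S_t|^4dt\le R_0^4.$$
These bounds imply $|\ell_j|\ge1/((m+1)R_0^2)$. They also make the seminorm $Q^{1/2}$ Lipschitz with constant $\sqrt d\,(m+1)R_0^2$.

Apply the previous step to a net of the sphere with mesh $c(DM)^{-O(m)}$. We obtain $Q^{1/2}\ge c(DM)^{-O(m)}$ on the whole sphere. For the bridge, the failure probability is at most
$$2^{d/2}\Big((M+1)e^{-M}+e^{CD\log(DM)-cM}\Big).$$
This is at most $e^{-k}$ when $M=\lceil C'(Dk)^2\rceil$ and $C'=C'(m)$ is large. ∎

## 4. The shifted polygon

### Self-similarity

Let $N\ge3$ and $H_N=\{\xi\in(\mathbb R^d)^N:\sum_j\xi_j=0\}$. Identify $\xi$ with the polygonal loop whose increments are $\xi_j/\sqrt N$. This embeds $H_N$ isometrically in $H$.

For $x\in\mathbb R^d$, let $\Lambda_x$ be the algebra homomorphism with $e_0\mapsto e_0/N+x/\sqrt N$ and $e_i\mapsto e_i/\sqrt N$ for $i\ge1$. Put
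$$\Phi(\xi,\mathbf y)=(\Lambda_{\xi_1}y_1)\cdots(\Lambda_{\xi_N}y_N),\qquad\Phi_0(\xi)=\Phi(\xi,e^{e_0},\dots,e^{e_0}).$$
Here $\Phi_0(\xi)$ is the signature of the polygon. Adding a rescaled loop with signature $y_j$ to its $j$th piece, for each $j$, gives a loop with signature $\Phi(\xi,\mathbf y)$. The map $\Phi$ is linear in each $y_j$ and has degree at most $m$ in $\xi$.

Let $\xi$ be standard Gaussian on $H_N$, and let $\mathbf Y\sim\nu^{\otimes N}$ be independent of it. Put $\widehat Y=\Phi(\xi,\mathbf Y)$. Then
$$\big(\widehat Y,\Phi_0(\xi)\big)\overset{\rm law}=\big(S(B),S(B^N)\big).\tag{2}$$

### The directions of the shift

Define $J(\xi):H_N\to\mathfrak n$ by $J(\xi)\phi=(\partial_\phi\Phi_0(\xi))\Phi_0(\xi)^{-1}$. It is a polynomial in $\xi$ of degree at most $2m$.

For $0<\tau<1$, write $\xi=\sqrt{1-\tau^2}\,a+\tau b$ with $a,b$ independent standard Gaussians on $H_N$. Assume $N>n$. By Gram–Schmidt, choose an isometry $U=U(a):\mathbb R^n\to H_N$ whose range contains that of $J(a)^*$. Set
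$$G=U^*b,\qquad\zeta=\xi-\tau UG,\qquad\omega=(a,\zeta),\qquad A=J(a)U .$$
Then $G$ is standard Gaussian on $\mathbb R^n$, and $\omega,G,\mathbf Y$ are independent.

Let $\mathcal P$ be the space of polynomial maps $\mathbb R^n\to\mathbb T$ of degree at most $m$, with the $L^2(\gamma)$ norm $\|\cdot\|$. Its dimension is at most $D^{m+1}$. Define $P,Z,R\in\mathcal P$ by
$$P(g)=\Phi_0(\zeta+\tau Ug),\qquad Z(g)=\Phi(\zeta+\tau Ug,\mathbf Y)-P(g),$$
$$R(g)=P(g)P(0)^{-1}-1-\tau Ag.$$
Thus $\widehat Y=P(G)+Z(G)$.

Put $\theta=\mathbb E[\|Z\|^4\mid\omega]$. It is positive, because the coordinate $Z^{10}=N^{-3/2}\sum_jY_j^{10}$ is a nondegenerate Gaussian.

Let
$$\rho=2+\sqrt n+\sqrt{8\log N},\qquad L=C_1(D\log N)^{C_0m}.$$
Gaussian concentration gives $\mathbb P(|G|>\rho-1)\le N^{-4}$. Take the absolute constant $C_0$ and the constant $C_1=C_1(m)$ large enough that
$$L\ge\max\{100(m+n+\rho),\ \kappa K^4,\ \|Y\|_8^4\},\qquad |f(g)|\le L\|f\|\quad(f\in\mathcal P,\ |g|\le3\rho).\tag{3}$$
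By (F2), we can require the last bound for complex $f$ and $g$ too.

Call $\omega$ **good** if $A$ is invertible and
$$|A|,\ |A^{-1}|,\ |P(0)|\le L,\qquad\|R\|\le L\tau^2,\qquad\theta\le L/N^2 .$$

**Lemma 4.** If $C_0$ and $C_1$ are large enough, then $\mathbb P(\omega\text{ is not good})\le10N^{-4}$ whenever $N\ge L^2$ and $0<\tau<1$.

*Proof.* Write $\lesssim$ for inequality up to a factor $C(D\log N)^{O(m)}$. Each use of (F1) with $p=4\log N$, followed by Markov's inequality, discards an event of probability $N^{-4}$.

By Jensen's inequality, $\theta\le\mathbb E[|\widehat Y-\Phi_0(\xi)|^4\mid\omega]$. Hence (2) and Lemma 1 give $\theta\lesssim N^{-2}$.

Next let $F(a,\xi)$ be a polynomial of degree at most $2m$. The $L^2(\gamma)$ norm of $g\mapsto F(a,\zeta+\tau Ug)$ is $\mathbb E[|F|^2\mid\omega]^{1/2}$. Jensen's inequality, (F1) and (F2) therefore give
$$|F(a,\zeta+\tau Ug)|\lesssim(1+|g|)^{2m}\|F\|_2\qquad\text{for all }g.$$
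Apply this to $\Phi_0(\xi)$, $\nabla^2\Phi_0(\xi)$, $J(a)$ and $J(\xi)-J(a)$. The first three have $L^2$ norm at most $CD$. The last has norm at most $CD\tau$, because the $k$th chaos components of $J(\xi)$ and $J(a)$ have correlation $(1-\tau^2)^{k/2}$. It follows that $|P(0)|,|A|\lesssim1$. Moreover,
$$R(g)=\big(P(g)-P(0)-P'(0)g\big)P(0)^{-1}+\tau\big(J(\zeta)-J(a)\big)Ug,$$
so Taylor's theorem gives $\|R\|\lesssim\tau^2$.

It remains to bound $A^{-1}$. We have $|A^*\ell|=|J(a)^*\ell|$, and $a$ has the law of $B^N$. Put $Y_N=S(B^N)$, and extend $J(B^N)$ by zero on $H_N^\perp$. Then
$$\mathcal J-J(B^N)=\nabla(Y-Y_N)\,Y^{-1}+\nabla Y_N\,(Y^{-1}-Y_N^{-1}).$$
Bounding the four factors by (F1) and Lemma 1 shows that this has norm $\lesssim N^{-1/2}\le1/L$. For large $C_0,C_1$, this is at most half the lower bound in Lemma 3 with $k=4\log N$. Hence $|A^{-1}|\lesssim1$.

We discarded ten events in total. ∎

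From now on, let $N\ge3$ be the least integer with $N\ge L^{75}$. Then $N\le CD^{O(m)}$. Fix
$$\tau=L^{-8},\qquad\epsilon=\tau^2,\qquad\delta=\frac{4L}{N^2\epsilon^4}=\frac{4L^{65}}{N^2}<\frac1{10}.$$

### Matching the integrals

Let $\omega$ be good. For $z$ in the complexification of $\mathcal P$, define
$$F_z(g)=(\tau A)^{-1}\Pi\log\big((P(g)+z(g))P(0)^{-1}\big),$$
where $\log(1+v)$ means $\sum_{k=1}^m(-1)^{k-1}v^k/k$. If $z$ is $0$ or $Z$ and $g$ is real, then $P(g)+z(g)$ is a loop signature. In these cases,
$$P(g)+z(g)=\exp\big(\tau AF_z(g)\big)P(0).\tag{4}$$
Let $\mathcal X=\{x\in\mathbb R^n:|x|\le2\rho,\ |F_0(x)|\le\rho\}$.

**Lemma 5.** Let $\omega$ be good and $\|z\|\le2\epsilon$.

(a) For complex $|g|\le3\rho$, we have $|F_z(g)-g|\le L^{-2}$ and $|P(g)|\le L^2$.

(b) The map $F_z$ is injective on $\{|g|\le2\rho\}$, and the image of this ball contains the ball of radius $\rho$. For real $z$, the same holds for the real balls.

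(c) For $x\in\mathcal X$, let $g=g_x(z)$ be the solution of $F_z(g)=F_0(x)$ given by (b). Then
$$h_x(z)=\exp\Big(\tfrac12\sum_i(x_i^2-g_i^2)\Big)\frac{\det F_0'(x)}{\det F_z'(g)}$$
is holomorphic in $z$, and $|h_x(z)-1|\le\frac12$. It can be computed to within $2^{-k}$ using $k$ fixed-point iterations.

*Proof.* Put $v=(P(g)+z(g))P(0)^{-1}-1$. By (3),
$$|v-\tau Ag|\le L^2\tau^2+2\sqrt{m+1}\,L^2\tau^2\le L^3\tau^2,\qquad|v|\le L^2\tau.$$
Also $|\log(1+v)-v|\le\sqrt{m+1}\,|v|^2$. Thus $|\log(1+v)-\tau Ag|\le L^5\tau^2$, and so $|F_z(g)-g|\le L^6\tau=L^{-2}$. Taking $z=0$ gives $P(g)=(1+v)P(0)$, whence $|P(g)|\le L^2$.

Put $\eta=L^{-2}$. On $|g|\le2\rho$, Cauchy's estimates give $|F_z'-I|_{\rm op}\le\eta$ and $|F_z''|_{\rm op}\le\eta$. So for $|x'|\le\rho$, the map $g\mapsto g-F_z(g)+x'$ is an $\eta$-contraction of this ball into itself. This proves (b).

Take $x'=F_0(x)$ and iterate from $x$. The iterates are polynomials in $z$ and stay within $2\eta$ of $x$. The $k$th is within $2\eta^{k+1}$ of $g_x(z)$, which is therefore holomorphic. We obtain $|\log h_x(z)|\le4(\rho+n)\eta\le1/L$. On $|g-x|\le2\eta$, the formula defining $h_x$ is $L$-Lipschitz in $g$. This gives the last claim. ∎

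Define the events
$$\mathcal Z=\{\|Z\|\le\epsilon\},\qquad\mathcal M=\mathcal Z\cap\{\omega\text{ good},\ |G|\le2\rho,\ |F_Z(G)|\le\rho\}.$$
On $\mathcal M$ there is a unique $x\in\mathcal X$ with $G=g_x(Z)$, and (4) gives $\widehat Y=P(x)$. In words, *the polygon shifted by $\tau U(x-G)$ has exactly the signature of the Brownian bridge.*

Changing variables from $G$ to $x$ gives, for measurable $f\ge0$,
$$\mathbb E[f(\widehat Y);\mathcal M]=\mathbb E\Big[1_{\{\omega\text{ good}\}}\int_{\mathcal X}f(P(x))\,\bar h_x\,\gamma(dx)\Big],\qquad\bar h_x=\mathbb E[1_{\mathcal Z}h_x(Z)\mid\omega].\tag{5}$$

We cannot compute $\bar h_x$ directly, but moments approximate it closely. Let $T_x$ be the cubic Taylor polynomial of $h_x$ at $z=0$. By Cauchy's estimates, the degree-$k$ term of $h_x$ is at most $2(\|z\|/2\epsilon)^k$ in modulus. Treating $\|z\|\le\epsilon$ and $\|z\|>\epsilon$ separately gives
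$$\big|1_{\{\|z\|\le\epsilon\}}h_x(z)-T_x(z)\big|\le4\|z\|^4/\epsilon^4\qquad\text{for all }z\in\mathcal P.\tag{6}$$

Let $\mathbb Q_\omega$ be the law of $\mathbf Y$ with density $\|Z\|^4/\theta$ relative to $\nu^{\otimes N}$. Put
$$\bar T_x=\mathbb E[T_x(Z)\mid\omega],\qquad\chi_x=\frac{\theta}{\|Z\|^4}\big(1_{\mathcal Z}h_x(Z)-T_x(Z)\big).$$
For good $\omega$ and $x\in\mathcal X$,
$$|\chi_x|\le\delta,\qquad\bar h_x=\bar T_x+\mathbb E_{\mathbb Q_\omega}\chi_x,\qquad\delta\le\bar T_x\le2-\delta.\tag{7}$$
The first two claims follow from (6). For the third, Markov's inequality gives $\mathbb P(\mathcal Z^c\mid\omega)\le\delta$, so $\frac12(1-\delta)\le\bar h_x\le\frac32$.

## 5. The algorithm

For now, suppose that an oracle supplies independent samples from $\nu^*$.

**Lemma 6.** Let $\Psi(\mathbf y)$ take values in a Euclidean space and be affine in each $y_j$, with $\mathbb E|\Psi(\mathbf Y)|^4>0$. The law proportional to $|\Psi|^4\nu^{\otimes N}$ can be sampled with at most $NL$ oracle calls in expectation.

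*Proof.* On $\operatorname{supp}\nu$ affine functions are linear, since $y^\emptyset=1$. Apply Lemma 2(b) to each coordinate of $\Psi$ as a function of $y_j$. Summing squares and using Jensen's inequality gives
$$|\Psi(\mathbf y)|^4\le K^4|y_j|^4\int|\Psi(\mathbf y)|^4\,\nu(dy_j).$$
Integrate out $y_{j+1},\dots,y_N$. The conditional density $q_j$ of $y_j$ given $y_1,\dots,y_{j-1}$, relative to $\nu$, then satisfies $q_j(y)\le K^4|y|^4$.

Sample the coordinates in order, accepting an oracle sample $y$ with probability $q_j(y)/(K^4|y|^4)$. Each coordinate takes $\kappa K^4\le L$ calls on average. ∎

### Three trials

Let $\mathcal C=\{\omega\text{ good},\ |G|\le\rho-1\}$. This event does not involve $\mathbf Y$, and $\mathbb P(\mathcal C^c)\le11N^{-4}$. Lemma 5(a) gives $\mathcal C\cap\mathcal Z\subset\mathcal M$. Hence the events
$$\mathcal E_1=\mathcal M,\qquad\mathcal E_2=\mathcal C\cap\mathcal Z^c,\qquad\mathcal E_3=\mathcal C^c\cap\mathcal M^c$$
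partition the probability space.

Set $\beta_1=2L^8$, $\beta_2=4L^8\delta$ and $\beta_3=\kappa$. Trial $i$ below either fails or returns a point. For every Borel set $\Gamma$, it returns a point of $\Gamma$ with probability
$$\beta_i^{-1}\,\mathbb E\big[|\widehat Y|^4;\ \widehat Y\in\Gamma,\ \mathcal E_i\big].\tag{8}$$

**Trial 1 (the shifted polygon).**

1. Draw $(\omega,G)$ and put $x=G$. Fail unless $\omega$ is good and $x\in\mathcal X$.
2. Draw $u$ uniformly from $[0,2]$. If $u>\bar T_x+\delta$, fail. If $u<\bar T_x-\delta$, go to step 4.
3. Draw $\mathbf Y\sim\mathbb Q_\omega$ by Lemma 6. Fail if $u>\bar T_x+\chi_x$.
4. Return $P(x)$ with probability $|P(x)|^4/L^8$; otherwise fail.

Given $(\omega,x)$ passing step 1, (7) shows that step 4 is reached with probability $\bar h_x/2$. So (5) gives (8). The oracle is used with probability at most $\delta$.

**Trial 2 (a large perturbation).**

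1. Draw $(\omega,G)$. Fail unless $\mathcal C$ holds.
2. Draw $\mathbf Y\sim\mathbb Q_\omega$. Fail if $\|Z\|\le\epsilon$.
3. Return $\widehat Y$ with probability $\theta|\widehat Y|^4/(\beta_2\|Z\|^4)$; otherwise fail.

In step 3 we have $|\widehat Y|\le L^2+L\|Z\|\le2L^2\|Z\|/\epsilon$, so the stated probability is at most one. The factor $\theta/\|Z\|^4$ cancels the density of $\mathbb Q_\omega$, which gives (8).

**Trial 3 (atypical Gaussian data).**

1. Draw $\xi$ with density $\kappa^{-1}\int|\Phi(\xi,\mathbf y)|^4\nu^{\otimes N}(d\mathbf y)$ relative to $\gamma$.
2. Draw $a$ from its original Gaussian conditional law given $\xi$. This determines $(\omega,G)$. Fail if $\mathcal C$ holds.
3. Draw $\mathbf Y$ by Lemma 6 with $\Psi=\Phi(\xi,\cdot)$. Fail if $\mathcal M$ holds; otherwise return $\widehat Y$.

This trial samples from $\kappa^{-1}|\widehat Y|^4\,d\mathbb P$ and keeps the outcome on $\mathcal E_3$, so (8) holds. By Cauchy–Schwarz and (3), it uses the oracle with probability
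$$\kappa^{-1}\mathbb E[|\widehat Y|^4;\mathcal C^c]\le\frac{4L}{\kappa N^2}.$$

**Procedure SAMPLE.** Choose $i\in\{1,2,3\}$ with probability proportional to $\beta_i$, and run Trial $i$. Repeat independently until a point is returned.

By (2) and (8), the output has law $\nu^*$. By Wald's identity, Trial $i$ is run $\beta_i/\kappa\le\beta_i$ times on average. The expected number of oracle calls is therefore at most
$$NL\Big(2L^8\delta+4L^8\delta+\frac{4L}{N^2}\Big)\le\frac{28L^{74}}N\le\frac12.\tag{9}$$

### Work apart from oracle calls

The expected number of trials is at most $L^9$. We check that each has expected cost $CN^{O(1)}D^{O(m)}$.

*Linear algebra.* The objects $U,A,P,R,F_z$ and, given $\mathbf Y$, $Z$ are computed by polynomial arithmetic and linear algebra in dimension $ND^{O(m)}$. Since $g_x(0)=x$, the polynomial $T_x$ is obtained exactly by inverting a power series to order three.

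*Conditional moments.* Make $\mathcal P$ an algebra by truncating above degree $m$ in $g$. Then $P+Z$ is a product of $N$ factors, and the $j$th is linear in $Y_j$. Its constant coordinate is $1$. So every polynomial of degree at most four in $Z$ is a linear function of $(P+Z)^{\otimes4}$, which is the product of the fourth tensor powers of the factors.

To condition on $\omega,Y_1,\dots,Y_j$, replace the later tensor powers by their means, known from (F3). This computes $\theta$, $\bar T_x$ and the densities $q_j$ of Lemma 6. The same method handles $\Psi=\Phi(\xi,\cdot)$.

*The comparison in Trial 1.* After $k$ iterations in Lemma 5(c), we know $\chi_x$ to within $2^{-k}\theta/\|Z\|^4$. Stop when this decides the comparison with $u$. The variable $u$ has density $\frac12$, and $\mathbb E_{\mathbb Q_\omega}[\theta/\|Z\|^4]\le1$. So a trial needs more than $k$ iterations with probability at most $2^{1-k}$. The decision is exact, and the expected number of iterations is bounded.

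*The draw of $\xi$ in Trial 3.* Under $\gamma$, the partial sums $\sigma_j=\xi_1+\dots+\xi_j$ form a Gaussian Markov chain. The function
$$\mathbb E\Big[\prod_{i>j}(\Lambda_{\xi_i}Y_i)^{\otimes4}\ \Big|\ \sigma_j\Big]$$
is a polynomial of degree at most $4m$ in $d$ variables, computable by backward recursion. We can therefore draw $\xi_1,\dots,\xi_{N-1}$ in order.

After an affine change of variables, each conditional law is $q\gamma$ on $\mathbb R^d$. Here $q\ge0$ is a known polynomial of degree at most $4m$ and mean one. By (F1) and interpolation, $\|q\|_2\le C$. Then (F2) gives $q(x)\le Cd^{O(m)}e^{|x|^2/(4d)}$. The measure $e^{|x|^2/(4d)}\gamma(dx)$ is a multiple of a Gaussian law and has mass at most $2$. So rejection sampling takes $Cd^{O(m)}$ proposals on average.

In total, SAMPLE does expected work at most $CD^{O(m)}$ outside its oracle calls.

### Removing the oracle

Answer each oracle call by a fresh run of SAMPLE. Index the potential runs by the nodes of an infinite tree, with independent randomness at each node.

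Let $\mathrm{SAMPLE}_k$ be the version that uses a true oracle at depth $k$. By induction on $k$, it terminates and has output law $\nu^*$. Whether a node is invoked is independent of the randomness in its own subtree. Hence (9) bounds the expected number of invoked nodes at depth $j\le k$ by $2^{-j}$.

The fully recursive procedure agrees with $\mathrm{SAMPLE}_k$ unless depth $k$ is reached, which has probability at most $2^{-k}$. It therefore terminates almost surely, and its output has law exactly $\nu^*$. By monotone convergence, it uses at most two runs on average, and its total expected work is at most $CD^{O(m)}$.

## 6. Proofs of the theorems

### Proof of Theorem 1

Every output of SAMPLE is the signature of an explicit polygonal loop. In Trial 1 this loop is $\xi=\zeta+\tau Ux$. In Trials 2 and 3 it is $\xi$ with the $N$ accepted loops, rescaled, added to its pieces. Each run contributes at most $N$ pieces, so the loop can be assembled within the same cost bound.

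Accept an output $y$ with probability $|y|^{-4}\le1$, and repeat until acceptance. This takes $\kappa\le CD^2$ runs on average and gives a loop whose signature has law $\nu$. Add $tW_1$, where $W_1$ is either an independent standard Gaussian or the prescribed endpoint. Since $D\le2(d+1)^m$, this proves claims 1 and 2 and the conditional version.

For claim 3, it suffices to bound the moments of the length of the loop from SAMPLE, since the final rejection multiplies probabilities by at most $\kappa$. Constants may now depend on $d$ and on the order of the moment. Define
$$\lambda^{(0)}=0,\qquad\lambda^{(k+1)}=|\xi|+\sum_j\lambda^{(k)}_j.$$
Here $\xi$ belongs to the successful trial. The sum is over the $N$ sub-runs used in the output, and it is empty for Trial 1. The polygon $\xi$ has length at most $|\xi|$, so the output loop has length at most $\lim_k\lambda^{(k)}$.

On success in Trial 1, the law of $\xi$ is dominated by a multiple of $\gamma$. On success in Trial 2 or 3, the law of $(\xi,\mathbf y)$ is dominated by $|\Phi|^4\,\gamma\otimes\nu^{\otimes N}$, and
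$$|\Phi(\xi,\mathbf y)|^4\le\mathrm{const}\cdot(1+|\xi|)^{4m}\prod_j|y_j|^4.$$
The procedure sees a sub-run only through its output. Hence the joint law of $\xi$ and the accepted sub-runs is dominated by a multiple of $(1+|\xi|)^{4m}\gamma(d\xi)$ times the law of $N$ independent runs.

We show by induction on the integer $p\ge1$ that $\sup_k\mathbb E(\lambda^{(k)})^p<\infty$. Expand $(\lambda^{(k+1)})^p$. Terms in which every $\lambda^{(k)}_j$ has exponent below $p$ have bounded expectation, by the domination just proved and the induction hypothesis. The remaining terms sum to $\sum_j(\lambda_j^{(k)})^p$, which is at most the same sum over all calls made by the run. By Wald's identity and (9),
$$\mathbb E(\lambda^{(k+1)})^p\le\mathrm{const}+\tfrac12\,\mathbb E(\lambda^{(k)})^p .$$
This closes the induction. Monotone convergence proves claim 3. ∎

### Proof of Theorem 2

On each time step, independently, draw a Brownian segment from its regular conditional law given that its signature equals that of the sampled polygon. By Theorem 1, these segments concatenate to a Brownian motion. This draw only defines the coupling; the scheme does not perform it.

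From a common starting point $x$, the SDE step and the ODE step have the same Taylor polynomial
$$\sum_{k\le m}\ \sum_{|w|=k}(V_{w_1}\cdots V_{w_k}\mathrm{id})(x)\,S^w,$$
where $S$ is their common signature on that step.

Both remainders have $L^2$ norm $O(M^{-(m+1)/2})$, uniformly in $x$. For the SDE this is the Stratonovich–Taylor estimate [15, Chapter 5]. For the ODE, the remainder is at most a constant times $(M^{-1}+M^{-1/2}\lambda)^{m+1}$, where $\lambda$ is the length of the unscaled path. Claim 3 of Theorem 1 controls its moments.

The SDE step is $(1+O(1/M))$-Lipschitz in mean square with respect to its starting point. Therefore $E_k=\|X_{k/M}-\widehat X_{k/M}\|_2$ satisfies
$$E_{k+1}\le(1+O(1/M))E_k+O(M^{-r-3/2}).$$
It follows that $E_k=O(M^{-r-1/2})$. The $L^2$ norm of the maximal error is at most $(\sum_kE_k^2)^{1/2}=O(M^{-r})$.

The same argument applies when the ODE step is replaced by the Taylor polynomial. Each such step uses one sample from Theorem 1 and a fixed number of evaluations of the $V_i$ and their derivatives. ∎
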